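\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\half}{{\tfrac12}}

\title{Extended Horn inequalities\\ beyond the stable limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\pagestyle{plain}

\begin{abstract}
The extended Horn inequalities and a parity condition decide when a Newell-Littlewood number is nonzero. Do these inequalities also govern tensor products for a classical group of fixed rank? We prove that they do for ${\rm Sp}(2n)$ and ${\rm Spin}(2n+1)$, for every $n$, once two of the weights are regular. One regular weight is not enough. This settles conjectures of M.~Kapovich-J.~Millson and of B.~Kostant in types $B$ and $C$. We also prove Newell-Littlewood saturation for any number of factors.
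\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Fix $s\geq 3$. For a tuple $\bl=(\lambda^1,\ldots,\lambda^s)$ of dominant weights of a complex semisimple Lie algebra $\g$, let
\[m_\g(\bl)=\dim(V_{\lambda^1}\otimes\cdots\otimes V_{\lambda^s})^\g.\]
If the $\lambda^i$ are partitions and $\g$ has type $B$, $C$ or $D$ and large rank, this is the \emph{Newell-Littlewood number}
\begin{equation}\label{eq:NL}
N_\bl=\sum_{(\alpha_{ij})}\ \prod_{i=1}^s\Big\langle s_{\lambda^i},\prod_{j\neq i}s_{\alpha_{ij}}\Big\rangle .
\end{equation}
The sum is over partitions $\alpha_{ij}=\alpha_{ji}$, and $s_\lambda$ is a Schur function. For $s=3$ see \cite{KoT}; the general formula follows by iteration. Our subject is the problem:
\begin{center}
\emph{For which $\bl$ is $m_\g(\bl)>0$, when the rank is not assumed large?}
\end{center}

Let ${\sf Par}_n$ be the set of partitions with at most $n$ parts. For $I=\{i_1<\cdots<i_d\}$ put $\tau(I)=(i_d-d,\ldots,i_1-1)$. For $s=3$, S.~Gao-G.~Orelowitz-A.~Yong \cite{GOY} defined the \emph{extended Horn inequalities}
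\begin{equation}\label{eq:EH}
\sum_{i\in\Z/3}\Big(\sum_{a\in A_i}\lambda^i_a-\sum_{a\in A'_i}\lambda^i_a\Big)\geq 0 .
\end{equation}
Here $A_i,A_i'\subseteq[n]$ are disjoint, $|A_i|=|A'_{i+1}|+|A'_{i+2}|$, and there are $P_i,Q_i\subseteq[n]$ of size $|A'_i|$ for which the Littlewood-Richardson coefficients $c^{\tau(A'_i)}_{\tau(P_i),\tau(Q_i)}$ and $c^{\tau(A_i)}_{\tau(P_{i+1}),\tau(Q_{i+2})}$ are positive. They proved that $N_\bl>0$ implies \eqref{eq:EH} and conjectured a converse. The converse follows from their work with N.~Ressayre \cite{GORY} and a saturation theorem of J.~Min \cite{Min}.

\begin{theorem}[\cite{GOY,GORY,Min}]\label{thm:known}
Let $\bl\in{\sf Par}_n^3$.
\begin{itemize}
\item[(a)] All of \eqref{eq:EH} hold if and only if $m_{\mathfrak{sp}_{2n}}(t\bl)>0$ for some $t\in\Z_{>0}$.
\item[(b)] $N_\bl>0$ if and only if all of \eqref{eq:EH} hold and $\sum_i|\lambda^i|$ is even.
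\end{itemize}
\end{theorem}

In fixed rank, \emph{saturation} is the implication
\begin{equation}\label{eq:sat}
m_\g(t\bl)>0\ \Longrightarrow\ m_\g(\bl)>0\qquad(t\in\Z_{>0}),
\end{equation}
for $\bl$ with $\sum_i\lambda^i$ in the root lattice. For $s=3$ it is a theorem of A.~Knutson-T.~Tao \cite{KT} in type $A$, and of a recent OpenAI preprint \cite{OAI} in type $D$. It is false in types $B$ and $C$. There the known general conclusion is $m_\g(2\bl)>0$ \cite{BK,Sam,HS}. M.~Kapovich-J.~Millson \cite[Conjecture~1.4(2)]{KM} conjectured \eqref{eq:sat} for triples of \emph{regular} weights, that is, weights on no wall of the Weyl chamber. They proved it in rank two.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\g$ be $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_{2n+1}$, and let $s\geq3$. Suppose that $\sum_i\lambda^i$ is in the root lattice and that two of the $\lambda^i$ are regular. Then \eqref{eq:sat} holds.
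\end{theorem}

Spin weights are allowed, and regular means $\lambda_1>\cdots>\lambda_n>0$. Thus the Kapovich-Millson conjecture holds in types $B$ and $C$, under a weaker hypothesis and for any number of factors. In particular, \eqref{eq:EH} gives a classification in every rank.

\begin{corollary}\label{cor:horn}
Let $\bl$ be a triple of dominant weights of $\g$, two of them regular.
\begin{itemize}
\item[(C)] For $\g=\mathfrak{sp}_{2n}$, $m_\g(\bl)>0$ if and only if all of \eqref{eq:EH} hold and $\sum_i|\lambda^i|$ is even.
\item[(B)] For $\g=\mathfrak{so}_{2n+1}$, $m_\g(\bl)>0$ if and only if all of \eqref{eq:EH} hold and $\sum_i\lambda^i\in\Z^n$.
\end{itemize}
\end{corollary}

\begin{example}[Two is optimal]
For $\mathfrak{sp}_4\cong\mathfrak{so}_5$, the module $V_{(a,a)}^{\otimes2}$ is the sum of the $V_{(2b,2c)}$ with $a\geq b\geq c\geq0$. So $\bl=((3,1),(2,2),(2,2))$ has even size and one regular weight, and $m(\bl)=0<m(2\bl)$.
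\end{example}

Since the third weight may be singular, we also obtain B.~Kostant's conjecture in these types. Let $\rho$ be half the sum of the positive roots.

\begin{corollary}\label{cor:kostant}
In types $B$ and $C$, $V_\lambda$ occurs in $V_\rho\otimes V_\rho$ if and only if $2\rho-\lambda$ is a sum of positive roots.
\end{corollary}

In the stable limit no regularity is needed. The case $s=3$ of the next result is Min's theorem.

\begin{theorem}\label{thm:stable}
Let $\bl$ be any tuple of partitions with $\sum_i|\lambda^i|$ even. If $N_{t\bl}>0$ for some $t\in\Z_{>0}$, then $N_\bl>0$.
\end{theorem}

We do not classify, in fixed rank, the tuples with at most one regular weight.

Section~\ref{sec:2} treats tuples that do not split into smaller blocks. Maximizing the area of a path, so that its bends give a basis of roots, is an idea from the type $D$ work \cite{OAI}; we prove the version we need for all root systems. The obstruction formed by two odd blocks also appears in \cite{OAI}. Section~\ref{sec:3} removes it by a new method, a dimension count for isotropic subspaces. The framework there is related to the Pfaffian semi-invariants of S.~Sam \cite{Sam}. Section~\ref{sec:4} is independent of the rest. It uses the elision of honeycomb crossings from \cite{KT}, and Min's idea of pairing one-sided loops on a M\"obius strip.

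\section{Paths and irreducible tuples}\label{sec:2}

\subsection{A basis of roots}
Let $K$ be a compact connected group with roots $R\subset\R^n$, Weyl group $W$ and closed dominant chamber $C$. A \emph{solution} for $\bl\in(\R^n)^s$ is a choice of $X_i$ in the adjoint orbit of $\lambda^i$ with $\sum_iX_i=0$. Call $\bl$ \emph{feasible} if it has a solution. For a tuple of weights, $m(\bl)$ refers to their dominant conjugates.

In this subsection $K$ is semisimple. Then the feasible tuples in $C^s$ form a closed convex cone with nonempty interior, and a tuple of weights is feasible if and only if some $m(t\bl)$ is positive; see \cite{Kumar}.

A \emph{path} for $\bl\in C^s$ is a piecewise linear map $x:[1,s-1]\to C$ from $\lambda^1$ to $-w_0\lambda^s$. On the \emph{leg} $[i-1,i]$ its velocity must be $u(t)\lambda^i$, where the \emph{direction} $u(t)\in W$ weakly decreases in Bruhat order. The \emph{local time} on this leg is $\tau=t-i+1$. A \emph{$\tau$-chain} is a saturated Bruhat chain in $W\lambda^i$ whose steps $z\mapsto s_\beta z$ satisfy $\tau\langle z,\beta^\vee\rangle\in\Z$.

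P.~Littelmann's rule \cite{Lit} says that $m(\bl)$ counts the paths in which, at each break inside a leg, the two velocities are joined by a $\tau$-chain. Clearing denominators, we see:
\begin{equation}\label{eq:paths}
\begin{gathered}
\text{a rational $\bl\in C^s$ is feasible if and only if}\\
\text{it has a path with rational break times.}
\end{gathered}
\end{equation}
The next lemma is known (see \cite{LS}); we include a proof.

\begin{lemma}\label{lem:chain}
Let $\mu$ be a dominant weight. Suppose $u$ covers $v=s_\beta u$ in $W$ and $\tau\langle u\mu,\beta^\vee\rangle\in\Z$. Then a $\tau$-chain, possibly of length zero, joins $u\mu$ to $v\mu$.
\end{lemma}
\begin{proof}
Let $R'=\{\alpha\in R:\tau\langle u\mu,\alpha^\vee\rangle\in\Z\}$, with Weyl group $W'$. Every point of $W'u\mu$ defines the same $R'$. Let $l'(z)$ and $l''(z)$ count the positive roots in $R'$ and outside $R'$, respectively, that are negative on $z$.

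Reflecting $z$ in a positive root $\gamma\in R'$ that is negative on $z$ lowers $l'$ and does not raise $l''$. To see this, send a root $\alpha$ counted for $s_\gamma z$ to $s_\gamma\alpha$ if that is positive, and to $\alpha$ otherwise. This injects into the roots counted for $z$ and misses $\gamma$.

Since $u$ covers $v$, it follows that $l''(u\rho)=l''(v\rho)$. No root outside $R'$ vanishes on $u\mu$ or $v\mu$, so $l''(u\mu)=l''(v\mu)$. Take a saturated chain from $u\mu$ to $v\mu$ in the Bruhat order of $W'u\mu$. Along it $l''$ is constant, so it is saturated in $W\mu$.
\end{proof}

\begin{proposition}\label{prop:basis}
The feasible tuples are a finite union of closed sets $\Gamma$. Each comes with $w_1,\ldots,w_s\in W$ and linearly independent roots $\beta_1,\ldots,\beta_n$ such that, for all $\bl\in\Gamma$:
\begin{itemize}
\item[(a)] $(w_i\lambda^i)_i$ is feasible for each connected subgroup $K'\subseteq K$ that contains the maximal torus and has all $\beta_k$ as roots;
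\item[(b)] if the $\lambda^i$ are weights and $\sum_iw_i\lambda^i\in\sum_k\Z\beta_k$, then $m(\bl)>0$.
\end{itemize}
\end{proposition}
\begin{proof}
It suffices to cover the dominant tuples. First let $\bl$ be feasible, rational and regular, with $(\lambda^1,\lambda^s)$ outside finitely many hyperplanes that depend on the other entries and are specified below. Such tuples are dense in the cone. The paths for $\bl$ form a nonempty compact set. Choose $x$ maximizing $\int\langle\rho,x(t)\rangle\,dt$.

\smallskip\noindent\emph{Step 1: unfolding.}
Suppose that $x(t)$ has stabilizer $W_I$ at a time $t$ inside leg $i$. Let $w_I$ be the longest element of $W_I$. Velocities are regular, so the incoming direction $u$ is longest in $W_Iu$ and the outgoing direction $v$ is shortest in $W_Iv$. Put $v'=w_Iv$. By the standard properties of parabolic quotients \cite[\S2.5]{BB},
\begin{equation}\label{eq:parabolic}
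gu\geq gv'\quad\text{for all }g\in W_I.
\end{equation}
Apply $w_I$ to the rest of the path, and do so successively at all such times. This gives a map $y$ to $\R^n$ whose projection to $C$ is $x$. Its \emph{bends} are the times $t_k$ inside legs at which $u\neq v'$; the case $I=\emptyset$ is included. Let $d_k$ be the jump of the velocity of $y$ at $t_k$. Then
\begin{equation}\label{eq:end}
\sum_iw_i\lambda^i=\sum_k\tau_kd_k .
\end{equation}
Here $w_1=1$, $w_s\lambda^s=-y(s-1)$, and otherwise $w_i\lambda^i$ is the last velocity of $y$ on leg $i$.

\smallskip\noindent\emph{Step 2: the $d_k$ are independent.}
Move the bend times slightly, keeping the velocities and \eqref{eq:end}. The result $\tilde y$ projects to a path. Indeed, near a bend the projection uses only $W_I$, so \eqref{eq:parabolic} applies; and on a wall the projected direction drops to the shortest element of its coset.

Let $\rho(t)\in W\rho$ lie in the chamber of $y(t)$. The integral for the projection of $\tilde y$ is at least
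\[F(\tilde y)=\int\langle\rho(t),\tilde y(t)\rangle\,dt,\]
with equality at $y$. Now $F$ is a sum of functions of the separate bend times, and
\[\frac{\partial F}{\partial t_k}=-\langle\rho_k,d_k\rangle,\qquad\text{where }\rho_k=\int_{t_k}^{s-1}\rho(t)\,dt .\]
By \eqref{eq:parabolic} for $g=1$ and $g=w_I$, we have $\langle\rho(t),d_k\rangle>0$ on both sides of $t_k$. So $F$ is strictly convex near $y$. A linear relation among the $d_k$ would allow a motion in two opposite directions, and one of them would increase $F$. Hence there is no relation.

For fixed $\lambda^2,\ldots,\lambda^{s-1}$, the $d_k$ come from a finite set. So for generic $(\lambda^1,\lambda^s)$, \eqref{eq:end} forces exactly $n$ bends. Then $y-\lambda^1$ is determined, up to finitely many choices, by $\lambda^1+w_s\lambda^s$. Genericity of $\lambda^1$ now ensures that no bend or end of a leg lies on a wall, and that $y$ meets one wall at a time.

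\smallskip\noindent\emph{Step 3: bends are covers.}
Suppose the directions $u>v$ of $x$ at the bend $t_j$, on leg $i$, do not form a cover. Choose coordinates so that $y=x$ near $t_j$. Define a linear form $\Phi$ by $\Phi(d_k)=\langle\rho_k-\rho_j,d_k\rangle$ for all $k$. Note that $\Phi(d_j)=0$.

Given $u>z>v$, split $d_j$ into $d'=z\lambda^i-u\lambda^i$ and $d''=v\lambda^i-z\lambda^i$. Delay the jump $d''$ by $\epsilon>0$ relative to $d'$, and adjust the $n$ bend times to keep \eqref{eq:end}. The result projects to a path. As before, $F$ is strictly convex in $\epsilon$, and its derivative at $0$ is $\Phi(d'')$. By maximality, $\Phi(d'')<0<\Phi(d')$.

Label each cover $z\lessdot s_\beta z$ by the positive root $\beta$. We have shown that every saturated chain from $v$ to $u$ has $\Phi<0$ on its first label and $\Phi>0$ on its last. Order the positive roots by decreasing $\Phi(\beta)/{\rm ht}(\beta)$, breaking ties by a perturbation of $\Phi$. This is a reflection order. By M.~Dyer's theorem \cite[\S4]{Dyer}, every Bruhat interval has a saturated chain whose labels increase in a given reflection order. This is a contradiction.

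Thus $\tau_kd_k=m_k\beta_k$ for a root $\beta_k$, where $m_k=-\tau_k\langle y'(t_k^-),\beta_k^\vee\rangle$. Call bends and wall crossings of $y$ \emph{events}. At every event the direction of $x$ drops by a cover.

\smallskip\noindent\emph{Step 4: limits.}
There are finitely many possible sequences of events and directions. Let $\Gamma$ be the closure of the set of tuples above that give a fixed one.

For (a), project $y$ to a chamber of $K'$ instead. At a bend, the velocity is reflected and grows by a multiple of a root of $K'$ that is positive on $y(t_k)$. So the result is a path for $K'$, and its break times are rational. Apply \eqref{eq:paths} and take limits.

For (b), take a limit of the maps $y$ and keep the ordered list of events, whose times may now coincide. By \eqref{eq:end} and the hypothesis, all $m_k$ are integers. The vector $y-\tau y'$ starts at $\lambda^1$. It changes by $-m_k\beta_k$ at a bend and by a weight at the end of a leg, and is otherwise constant. So it is always a weight. At a crossing of the wall of $\alpha$, this gives $\tau\langle y',\alpha^\vee\rangle\in\Z$. Hence Lemma~\ref{lem:chain} applies to every event, and Littelmann's rule gives $m(\bl)>0$.
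\end{proof}

\subsection{Irreducible tuples}
From now on $K$ is ${\rm Sp}(n)$ acting on ${\mathbb H}^n$ (type $C$), or ${\rm SO}(N)$ acting on $\R^N$ with $N=2n+1$ (type $B$) or $N=2n$ (type $D$). Weights lie in $\Z^n$, except for \emph{spin} weights, which lie in $(\Z+\half)^n$.

A tuple of weights is \emph{integral} if it has an even number of spin entries. In types $C$ and $D$, it is \emph{even} or \emph{odd} according to the sum of all its coordinates. A \emph{neighbor} of $\bl$ is a tuple $\bl+b$, where $b$ adds $\pm1$ to one coordinate of one entry.

A solution that preserves a subspace is a direct sum of solutions on it and on its orthogonal complement. The coordinates of each $\lambda^i$ are then divided, up to sign, between two \emph{blocks}. A feasible tuple is \emph{irreducible} if no solution preserves a proper nonzero subspace.

\begin{lemma}\label{lem:segment}
Let $\bl$ be integral. If $\bl+tb$ is feasible for one $t\in(0,1)$, then it is feasible for all $t\in[0,1]$.
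\end{lemma}
\begin{proof}
Feasibility is a closed condition. We show by induction on $n$ that it is open in $t\in(0,1)$. Take a solution at $t$. If the $X_i$ have zero common centralizer in ${\rm Lie}\,K$, then $(k_i)\mapsto\sum{\rm Ad}(k_i)X_i$ is a submersion at the identity, and all nearby tuples are feasible.

Otherwise the $X_i$ commute with some $\xi\neq0$. They preserve $\ker\xi$, and also the sum $M$ of the positive eigenspaces of $\sqrt{-1}\,\xi$ in the natural complex representation. Taking traces on $M$, a signed sum of $\dim M$ coordinates from each entry vanishes. At $t=0$ any such sum is an integer, so it cannot involve the moving coordinate. That coordinate therefore belongs to the block $\ker\xi$, which has smaller rank. Induction applies.
\end{proof}

\begin{proposition}\label{prop:irred}
Let $\bl$ be integral and irreducible.
\begin{itemize}
\item[(i)] If $\bl$ is even or of type $B$, then $m(\bl)>0$.
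\item[(ii)] If $\bl$ is odd or of type $B$, then $m(\bl+b)>0$ for every neighbor.
\end{itemize}
\end{proposition}
\begin{proof}
The groups ${\rm SO}(1)$ and ${\rm SO}(2)$ are trivial cases, so assume $K$ is semisimple. Attach to a basis of roots the graph on $[n]$ with an edge $aa'$ for each basis root $\pm\varepsilon_a\pm\varepsilon_{a'}$.

In types $C$ and $D$, suppose the graph is connected. After sign changes, a spanning tree generates the integer vectors of sum zero, and the remaining root has sum $\pm2$. So the basis generates the root lattice. In type $B$, it generates the root lattice $\Z^n$ if every component carries a short root. In all other cases the basis lies in a proper subgroup ${\rm Sp}(r)\times{\rm Sp}(n-r)$ or ${\rm SO}(2r)\times{\rm SO}(N-2r)$; call it \emph{split}.

For (i), choose $\Gamma\ni\bl$. Its basis is not split, by Proposition~\ref{prop:basis}(a). So Proposition~\ref{prop:basis}(b) applies.

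For (ii), a solution for $\bl$ has zero centralizer. Otherwise irreducibility would force $\ker\xi=0$, so the type would be $C$ or $D$, and the trace on $M$ would show that $\bl$ is even. Hence $\bl+tb$ is feasible for small $t$, and so for all $t\in[0,1]$ by Lemma~\ref{lem:segment}. Some $\Gamma$ contains $\bl+tb$ for a sequence of $t<1$ tending to $1$, and therefore contains $\bl+b$. If its basis were split, then $\bl+tb$ would divide into two feasible blocks. Lemma~\ref{lem:segment}, applied to the block of the moving coordinate, would make $\bl$ reducible. So Proposition~\ref{prop:basis}(b) applies to $\bl+b$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and its corollaries}\label{sec:3}

\subsection{A transversality criterion}
Let $G={\rm Sp}(V)$ or ${\rm SO}(V)$ be the complexification of $K$, and let $\bl$ be integral. For each $i$ choose a \emph{frame} of $V$: a basis $(v^i_a)$ in which $v^i_a$ pairs only with $v^i_{-a}$. The \emph{slots} $a$ run over $\pm1,\ldots,\pm n$, and also $0$ in type $B$. They have \emph{heights} $\ell^i_{\pm a}=\pm\lambda^i_a$ and $\ell^i_0=0$.

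Fix a large integer $D$. Let $E_i$ have a basis $e_c$ with $|c|\leq D$, where $c\in\Z$ if $\lambda^i$ is spin and $c\in\Z+\half$ otherwise. Give $E_i$ a nondegenerate form, of the same symmetry as that of $V$, in which $e_c$ pairs only with $e_{-c}$. The \emph{order} of a vector of $E_i$ is the least $c$ occurring in it. Let $B_i$ be the connected group of isometries of $E_i$ that preserve order; it is a Borel subgroup.

The orthogonal sum $E=\bigoplus_iE_i$ has even dimension. Its Lagrangian subspaces form one connected \emph{family} $\cL$ in type $C$, and two families otherwise. The form on $V\otimes E$ is symmetric. Let $U\subset V\otimes E$ be a maximal isotropic subspace containing
\[v^i_a\otimes e_c\in V\otimes E_i\qquad\text{whenever }\ell^i_a+c>0 .\]
These vectors span $U$, except in type $B$ with spin weights. In that case one adds any Lagrangian of the span of the vectors $v^i_0\otimes e_0$. The group $G^s$ acts on $V\otimes E=\bigoplus_iV\otimes E_i$. Say that $U$ is \emph{$\cL$-good} if
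\[gU\cap(V\otimes L)=0\]
for some, and hence for generic, $(g,L)\in G^s\times\cL$.

\begin{lemma}\label{lem:criterion}
For any choice of $U$, we have $m(\bl)>0$ if and only if $U$ is $\cL$-good for some family $\cL$.
\end{lemma}
\begin{proof}
Let ${\mathbb S}$ be the full spin module of $V\otimes E$. Two maximal isotropic subspaces are transverse if and only if their pure spinors pair nontrivially. The subspace $U$ is stable under a Borel subalgebra of $\g^s$, and half the sum of its weights is $\bl$. So the pure spinors of the $gU$ span a copy of $V_{\lambda^1}\otimes\cdots\otimes V_{\lambda^s}$ in ${\mathbb S}$. It remains to see that the pure spinors of the $V\otimes L$ span the invariants of the diagonal $\g$.

These spinors are invariant. Write ${\mathbb S}=\bigwedge(V\otimes L_0)$ for a Lagrangian $L_0$. By the first fundamental theorem \cite{Howe}, the invariants of ${\rm Sp}(V)$ or ${\rm O}(V)$ in this algebra are generated in degree two. They are therefore spanned by the exponentials of quadratic invariants, which are pure spinors of subspaces $V\otimes L$. In the orthogonal case we also need the vectors on which ${\rm O}(V)$ acts by the determinant. Moving $L_0$ to the other family twists the action by the determinant, so the same argument covers them.
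\end{proof}

\subsection{The blocks}
Assume now that $\lambda^1$ and $\lambda^2$ have no zero coordinate. In the orthogonal case let $r_i$ be the reflection of $E_i$ that negates $e_0$, or that exchanges $e_{1/2}$ and $e_{-1/2}$. It exchanges the two families. In type $D$, it preserves $U$ if $\lambda^i$ has no zero coordinate. So in type $D$, goodness of $\bl$ or of a neighbor does not depend on $\cL$. In type $B$, changing the family changes the parity of $\dim(gU\cap(V\otimes L))$, because $\dim V$ is odd.

Odd tuples have $m=0$. So Proposition~\ref{prop:irred}(i) and Lemma~\ref{lem:criterion} give, for irreducible $\bl$:
\begin{equation}\label{eq:good}
\begin{gathered}
\text{an even tuple is good for every family, an odd one for none,}\\
\text{and a tuple of type $B$ for exactly one.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:critical}
Let $\bl$ be irreducible and not $\cL$-good. For generic frames and generic $L\in\cL$, the space $U\cap(V\otimes L)$ is a line. Write a generator as $\sum_{i,a}v^i_a\otimes z^i_a$ with $z^i_a\in E_i$.
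\begin{itemize}
\item[(i)] For $a\neq0$, $z^i_a$ has order $\half-\ell^i_a$.
\item[(ii)] In type $B$, $z^i_0$ has order $0$ if $\lambda^i$ is spin. It has order $\half$ if $\lambda^i$ is not spin and has no zero coordinate.
\item[(iii)] Let $S_i$ be the span of the $B_i$-translates of the $z^i_a$. Let $\delta=0$ if $\lambda^i$ is spin and $\delta=\half$ otherwise. Then $e_\delta\in S_i$. If $\lambda^i\neq0$, then also $e_{-\delta}\in S_i$.
\end{itemize}
\end{lemma}
\begin{proof}
Each assertion in (i) and (ii) says that a certain coordinate of the generator is nonzero. Let $U'$ be the other maximal isotropic subspace containing the hyperplane of $U$ on which that coordinate vanishes. If $U'$ is transverse to $V\otimes L$, then $U\cap(V\otimes L)$ is a line not in the hyperplane. So it suffices to show that $U'$ is $\cL$-good.

In (i), $U'$ is a subspace attached to the neighbor in which $\ell^i_a$ drops by $1$. In (ii), $U'$ is another choice of $U$ in the spin case, and is $r_iU$ otherwise. In every case $U'$ is good for some family, by Proposition~\ref{prop:irred}. In types $C$ and $D$ the family does not matter. In type $B$, parity prevents $U$ and $U'$ from being good for the same family, so $U'$ is $\cL$-good.

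The space $S_i$ is spanned by basis vectors. With $e_c$ it contains $e_{c'}$ for all $c'>c$, except perhaps when the form is symmetric and $(c,c')=(-\half,\half)$. So (iii) follows from (i) and (ii), unless the type is $D$ and all $\ell^i_a=\pm1$. In that case, apply (i) to the other family and then apply $r_i$.
\end{proof}

The next lemma is the main step.

\begin{lemma}\label{lem:join}
Let $V=V_1\oplus V_2$ be an orthogonal sum of two irreducible blocks, neither of them $\cL$-good, with $\dim V_2$ even. Suppose that for $i=1,2$ the heights $\ell^i_a$ of all slots of $V$ are distinct. Then the sum is $\cL$-good.
\end{lemma}
\begin{proof}
Suppose not, and let $N_k=\dim V_k$. Take generic frames in the two blocks and a generic $L\in\cL$. Let $\phi'$ and $\phi''$ be the generators from Lemma~\ref{lem:critical}. View $\phi=\phi'+\phi''$ as a map $V\to L$, with components $\phi_i:V\to E_i$. The $z^i_a$ are the values of $\phi_i$ on the basis dual to frame $i$. Define bilinear forms
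\[\theta_i(x_1,x_2)=(\phi_ix_1,\phi_ix_2)\qquad(x_1\in V_1,\ x_2\in V_2).\]

\begin{claim}\label{claim:theta}
All $\theta_i$ vanish. The same holds for the generators at any $\tilde L$ near $L$.
\end{claim}
\begin{proof}
The space $U\cap(V\otimes L)$ is the plane spanned by $\phi'$ and $\phi''$. Let $\gamma\in\g$ act on $V\otimes E_i$ only. The pairing of $e^{t\gamma}U$ with $V\otimes L$ has this plane as its kernel at $t=0$. Its derivative on the plane is the alternating form $(\gamma\,\cdot,\cdot)$. If $(\gamma\phi',\phi'')\neq0$, the pairing is nondegenerate for small $t\neq0$, against our assumption. Every linear map $V_1\to V_2$ is a block of some $\gamma$, so $\theta_i=0$. By semicontinuity the two intersections remain lines near $L$, and the same proof applies there.
\end{proof}

Fix $i\in\{1,2\}$ and drop it from the notation. The vectors $z_a$ with $a\neq0$ have the distinct orders $\half-\ell_a$. By triangularity there are $y_a\in E_i$, of order $\ell_a-\half$, with $(y_a,z_{a'})=\delta_{aa'}$ for $a,a'\neq0$. Let $a\neq0$ be a slot of $V_1$ and $b$ a slot of $V_2$ with $\ell_a+\ell_b>0$. Then $\ell_a+\ell_b\geq1$, so the infinitesimal isometry
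\[X_{ab}:z\mapsto(y_a,z)y_b\pm(y_b,z)y_a\]
lies in ${\rm Lie}\,B_i$. For slots $a'\neq0$ of $V_1$ and $b'$ of $V_2$,
\begin{equation}\label{eq:X}
(z_{a'},X_{ab}z_{b'})=\pm\delta_{aa'}\delta_{bb'} .
\end{equation}
Exactly half of the pairs $(a,b)$ have $\ell_a+\ell_b>0$, whether or not $a=0$ is counted.

Suppose $V_1$ has type $B$. No slot $b$ of $V_2$ has height $\half$, since $z_0$ and $z_b$ would both have order $0$ and would pair nontrivially. Also, the order of $z_0$ differs from all the others unless $V_1$ has a slot of height $\half$.

Hence, in all types, $\ker\phi$ has dimension at most one and meets $V_2$ trivially. It is zero unless $V_1$ has type $B$ and has a slot of height $\half$ for both $i=1$ and $i=2$.

We now deform the $\phi_i$ independently, over smooth irreducible parameter spaces $Y_i$ described below. Each deformation keeps $\phi'$ and $\phi''$ in $U$. It preserves the forms $(\phi_i\cdot,\phi_i\cdot)$ on $V_1$ and on $V_2$, and near the base point it preserves the rank of $\phi$. The forms $\theta_i$ will vary in a fixed space of dimension $\kappa$.

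The locus $\sum_i\theta_i=0$ in $\prod_iY_i$ has codimension at most $\kappa$ at the base point. On it the image of $\phi$ is isotropic, so it lies in a Lagrangian $\tilde L$ near $L$. By Claim~\ref{claim:theta}, each $\theta_i$ vanishes there separately. Therefore
\begin{equation}\label{eq:count}
\kappa_1+\cdots+\kappa_s\leq\kappa,
\end{equation}
where $\kappa_i$ is the codimension of $\{\theta_i=0\}$ in $Y_i$ at the base point. Note that $\kappa_i$ is at least the rank of $d\theta_i$. We contradict \eqref{eq:count} in each of three cases.

\smallskip\noindent\emph{Case 1: ($\phi$ is injective.)}
Let $B_i$ act on $\phi_i|_{V_2}$ only. If $V_1$ has type $B$, also allow $z^i_0\mapsto z^i_0+y$, for $y$ in the space of vectors of positive order orthogonal to $\phi_i(V_1)$.

For $i=1,2$, use \eqref{eq:X}, and in type $B$ also the choices $y=y_b$ with $\ell_b>0$. The latter change only the entry $(z_0,z_b)$. We get $\kappa_i\geq N_1N_2/2$, while $\kappa=N_1N_2$.

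The block $V_2$ is odd by \eqref{eq:good}. So some $\lambda^j$ with $j\geq3$ is nonzero on it; otherwise $X_1=-X_2$ there, and it would be even. By Lemma~\ref{lem:critical}(iii), the spaces $S_j$ of the two blocks are not orthogonal. Thus $\theta_j$ does not vanish identically on $B_j$, and $\kappa_j\geq1$. This contradicts \eqref{eq:count}.

\smallskip\noindent\emph{Case 2: ($0\neq\ker\phi\subseteq V_1$.)}
Use only the action of $B_i$ on $\phi_i|_{V_2}$. The $\theta_i$ vanish on $\ker\phi\times V_2$, so $\kappa=(N_1-1)N_2$. By \eqref{eq:X}, $\kappa_1,\kappa_2\geq\kappa/2$. As in Case~1, some further $\kappa_j$ is positive.

\smallskip\noindent\emph{Case 3: ($\phi x_1=\phi x_2=\zeta\neq0$ with $x_k\in V_k$.)}
Let $Y_i$ be the identity component of the stabilizer of $\zeta_i$ in $B_i$, acting on $\phi_i|_{V_2}$. The $\theta_i$ continue to vanish on $x_1\times V_2$ and $V_1\times x_2$, so $\kappa=(N_1-1)(N_2-1)$.

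Fix $i\in\{1,2\}$. The relation $\phi_ix_1=\phi_ix_2$ writes $z_0$ as a combination of the other $z_a$. Since $z_0$ has order $0$, only slots of height at most $\half$ occur. The heights $\pm\half$ belong to $V_1$. So $\zeta_i$ has the order of some $z_{b_0}$, where $b_0$ is a slot of $V_2$ with $\ell_{b_0}\leq-\tfrac32$.

Replace $z_{b_0}$ by $\zeta_i$ in the construction of the $y_a$. Then $X_{ab}$ kills $\zeta_i$ for $b\neq b_0$. Fewer than $(N_1-1)/2$ slots $a$ of $V_1$ have $\ell_a+\ell_{b_0}>0$, as the slot of height $\half$ does not. Hence
\[\kappa_i>\half(N_1-1)N_2-\half(N_1-1)=\kappa/2\qquad(i=1,2),\]
which contradicts \eqref{eq:count}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Say $\lambda^1$ and $\lambda^2$ are regular. The tuple $\bl$ is integral and feasible. Choose a solution with the largest possible number of orthogonal summands. Its blocks are irreducible. We use the same space $E$ for all of them. A direct sum of $\cL$-good subspaces is $\cL$-good, because a generic $L$ serves for all summands.

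In type $C$ the number of odd blocks is even. Group them in pairs.

In type $B$ the kernel of $X_1$ is a line. So exactly one block has type $B$ (possibly of rank $0$), and the others have type $D$. By \eqref{eq:good}, we can choose $\cL$ so that the number of blocks that are not $\cL$-good is even. Group these in pairs.

By Lemma~\ref{lem:join}, each pair is $\cL$-good. Hence $U$ is $\cL$-good, and $m(\bl)>0$ by Lemma~\ref{lem:criterion}.\qed

\subsection{Proofs of Corollaries~\ref{cor:horn} and~\ref{cor:kostant}}
By \eqref{eq:paths}, feasibility depends only on $W$, so it is the same condition in types $B_n$ and $C_n$. By Theorem~\ref{thm:known}(a) and homogeneity, it is equivalent to \eqref{eq:EH}. The other condition in Corollary~\ref{cor:horn} says that $\sum_i\lambda^i$ is in the root lattice, which is necessary for $m(\bl)>0$. Theorem~\ref{thm:main} gives sufficiency.

In Corollary~\ref{cor:kostant} necessity is clear. R.~Chiriv\`i-S.~Kumar-A.~Maffei \cite{CKM} proved that if $\lambda$ is dominant and $2\rho-\lambda$ is a sum of positive roots, then $V_{t\lambda}\subseteq V_{t\rho}\otimes V_{t\rho}$ for some $t\geq1$. In types $B$ and $C$ all modules are self-dual. Apply Theorem~\ref{thm:main} to $(\rho,\rho,\lambda)$.\qed

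\section{Proof of Theorem~\ref{thm:stable}}\label{sec:4}

\subsection{Weaves}
Set $\lambda^{i+s}=\lambda^i$ for $i\in\Z$. Fix an integer $D\geq\max_i\lambda^i_1+3$, and let $I_i=[iD,iD+\lambda^i_1]$. The \emph{boxes} are the rectangles $I_i\times I_j$ with $i<j<i+s$. They are permuted by the glide reflection
\[\sigma(p,q)=(q,p+sD).\]

A \emph{weave} has one \emph{thread} for each $i\in\Z$ and each nonzero part $\lambda^i_a$. The thread runs upward from $(iD,-\infty)$ to $(iD+\lambda^i_a,+\infty)$. It consists of vertical pieces and finitely many segments of direction $(1,1)$, called \emph{rungs}, each contained in a box. We require that $\sigma$ permute the rungs, counted with multiplicity, and that $\sigma^2$ permute the threads compatibly. The length of a rung is its width. A \emph{lattice weave} has all its corners in $\Z^2$.

\begin{lemma}\label{lem:weave}
$N_\bl>0$ if and only if $\bl$ has a lattice weave.
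\end{lemma}
\begin{proof}
Cut the rungs of a lattice weave into unit steps, and let $x_{pq}$ count the steps ending at $(p,q)$. Fill each row of $\lambda^i$ with the values $q$ along its thread. The rows increase strictly, and still do so after each column is sorted. Transposing gives a semistandard tableau of the conjugate shape, with $x_{pq}$ entries $q$ in row $p-iD$. Conversely, a $\sigma$-invariant array on the boxes that encodes such tableaux gives a lattice weave.

The entries coming from $I_i\times I_j$ fill a skew shape $\vartheta_{ij}$. We use A.~Zelevinsky's form of the Littlewood-Richardson rule \cite{Zel} (see also \cite{vL}). It says that $\langle s_\vartheta,s_\eta\rangle$ counts the matrices that encode a semistandard tableau of shape $\vartheta$ and whose transposes encode one of shape $\eta$. So the number of arrays is
\[\sum_{(\vartheta_{ij})}\ \prod_{1\leq i<j\leq s}\langle s_{\vartheta_{ij}},s_{\vartheta_{j,i+s}}\rangle .\]
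Expanding in Schur functions gives \eqref{eq:NL} for the conjugate partitions. Finally, \eqref{eq:NL} is invariant under conjugation.
\end{proof}

Now assume $N_{t\bl}>0$. Scaling a lattice weave for $t\bl$ (with $tD$ in place of $D$) gives a weave for $\bl$. Choose a weave for $\bl$ with the fewest $\sigma$-orbits of rungs. Let ${\mathcal G}$ be the multigraph whose vertices are the threads modulo $\sigma^2$. Its edges are the $\sigma$-orbits of rungs; the orbit of $e$ joins the threads of $e$ and $\sigma e$.

\begin{claim}\label{claim:graph}
Each component of ${\mathcal G}$ is a tree, or has a single cycle, of odd length.
\end{claim}
\begin{proof}
In a minimal weave no rung has length zero, since it could be deleted. Suppose a vertical piece has length zero, so that consecutive rungs $e,e'$ meet at a point $z$. The threads of $\sigma e$ and $\sigma e'$ belong to the same partition and pass through $\sigma z$. If they differ, exchange their tails there, and likewise for their $\sigma^2$-translates. Now $e$ and $e'$ can be merged, against minimality.

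Once the order of the rungs on each thread is fixed, the weave is determined by the rung lengths. If the claim fails, the unsigned incidence matrix of ${\mathcal G}$ has a nonzero kernel vector. Vary the lengths along it; this preserves $\bl$. Some rung shrinks, so there is a first moment at which a rung or a vertical piece has length zero. This contradicts the previous paragraph.
\end{proof}

Removing leaves one by one shows that rungs off the cycles have integer length. On a cycle, the lengths are all in $\Z$ or all in $\Z+\half$. The second case occurs exactly when the parts in that component have odd sum. By hypothesis, the number of these \emph{odd components} is even.

\subsection{Removing the odd components}
Form an abstract trivalent graph ${\mathcal H}$, mapped to the plane. Its vertices are the ends of the rungs. Its edges are the rungs, the vertical pieces, and the horizontal $\sigma$-images of the vertical pieces. It is \emph{balanced}: the primitive vectors pointing along the edges at a vertex sum to zero. The quotient ${\mathcal H}/\sigma$ is homotopy equivalent to ${\mathcal G}$.

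Each edge has a constant coordinate $p$, $q$ or $q-p$, which lies in $\half\Z$. Call the edge \emph{fractional} if this is not an integer. Unbounded edges are not fractional, and each vertex meets zero or two fractional edges. So by Claim~\ref{claim:graph}, the fractional edges of ${\mathcal H}/\sigma$ form one \emph{loop} in each odd component, and every other edge has at most one end on a loop.

Passing an edge of ${\mathcal G}$ switches between threads and their $\sigma$-images. The cycles are odd, so each loop lifts to a curve invariant under an odd power of $\sigma$. Any two such curves meet in the plane. Indeed, both are invariant under a common glide reflection, which exchanges the two unbounded sides of either curve.

Group the loops in pairs. For each pair choose a common point $z\in(\half\Z)^2$: a transverse intersection of edges, or an end of an overlap. It is the midpoint of a unique primitive lattice segment $PQ$ in one of the three edge directions. This segment is transverse to the fractional edges through $z$. In the same way, each vertex of a loop is the midpoint of a primitive lattice segment along the line of its third edge.

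Cut each of the two loops at $z$ and orient it. Move all its vertices, and its two loose ends, to the endpoints of their segments on the left of the loop. Do this $\sigma$-equivariantly. Edge directions are preserved, and all vertices are now lattice points.

No length becomes negative. To see this, use the metric in which the three primitive directions are unit vectors at equal angles. An edge of a loop changes in length by $\pm\frac14$ at each end, and any other edge changes by at most $\half$. So each new length is an integer that is at least $-\half$.

Odd powers of $\sigma$ reverse orientation. Hence the two loose ends of a loop go to different endpoints of $PQ$, and reversing the loop exchanges them. Let $d_1,d_2$ be the primitive directions of the two cut edges, pointing to the same side of $PQ$. Name $P$ and $Q$ so that $d_1-d_2$ is $0$ or $P-Q$. Orient the loops so that the loose edges leave $P$ in the directions $d_1,-d_2$, and leave $Q$ in the directions $-d_1,d_2$. If $d_1\neq d_2$, add the segment $PQ$ and its $\sigma$-images.

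After treating all pairs, we have a $\sigma$-invariant multiset of unit lattice segments. It is balanced at every point and has the same unbounded rays as before. The $q$-component of the balancing says that the vertical and diagonal segments form an upward flow. Decompose this flow into paths, periodically under $\sigma^2$.

Every diagonal segment is within distance $1$, in each coordinate, of a bounded edge of ${\mathcal H}$. More precisely, it is a displaced rung or a segment $PQ$, and in the latter case $z$ lies on a vertical piece and on a horizontal piece. By the choice of $D$, no path crosses the gap between two intervals $I_i$. So the paths are threads for $\bl$, and by $\sigma$-invariance each diagonal segment lies in some $I_i\times I_j$. The distance bound forces $i<j<i+s$. We have a lattice weave, and $N_\bl>0$ by Lemma~\ref{lem:weave}.\qed

\end{document}
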